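\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\Lv}{\mathcal L}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title[Extremal discs and the K\"ahler--Ricci flow]{Extremal Discs, Singular Times, and Long-Time Existence of the K\"ahler--Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a complete noncompact K\"ahler manifold with bounded positive holomorphic bisectional curvature. We prove that the K\"ahler--Ricci flow on $M$ exists for all time with bounded curvature at each time. No hypothesis on volume growth, curvature decay or injectivity radius is needed. This settles the long-time existence problem left open by Shi's work. For bounded nonnegative bisectional curvature, the flow is immortal if and only if $M$ contains no rational curve. We also compute the singular time of every complete K\"ahler metric of bounded curvature in terms of holomorphic discs with short boundary. As an application, a complete K\"ahler manifold of bounded geometry and uniformly positive scalar curvature is covered by rational curves, with a sharp bound on their area.
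\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $(M,\omega)$ is a connected complete K\"ahler manifold of dimension $n\ge1$ with bounded curvature. By Shi \cite{Shi89,Shi97} and Chen and Zhu \cite{CZ06}, the K\"ahler--Ricci flow
\[
 \partial_t\omega_t=-\Ric(\omega_t),\qquad \omega_0=\omega,
\]
has a unique maximal solution on an interval $[0,T)$ whose curvature is bounded on $M\times[0,t]$ for each $t<T$. We call $T$ the \emph{singular time}, and we call the flow \emph{immortal} if $T=\infty$. We write $S=\tr_\omega\Ric$, which is half the Riemannian scalar curvature.

Suppose that $n=1$ and $S\ge0$. The flow on $\mathbb P^1$ ends when the area reaches zero, and in every other case it is immortal. Thus
\begin{equation}\label{eq:curve}
 T=\infty\quad\Longleftrightarrow\quad M\text{ contains no rational curve}.
\end{equation}

Shi introduced the flow on noncompact manifolds as an approach to Yau's uniformization conjecture. He proved immortality for nonnegative bisectional curvature when the average of $S$ over $B(x,r)$ decays like a power of $r$, uniformly in $x$ \cite{Shi97}. Ni and Tam reduced the hypothesis to uniform decay at any rate \cite{NT04}. This left the problem of whether bounded positive bisectional curvature suffices by itself. See \cite{CT08,CLT17} for the background.

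We prove that it does, and that \eqref{eq:curve} holds in every dimension.

\subsection{Long-time existence}

\begin{maintheorem}\label{thm:A}
Let $(M,\omega)$ be a complete K\"ahler manifold with bounded nonnegative holomorphic bisectional curvature. The following conditions are equivalent.
\begin{enumerate}
\item[(i)] The K\"ahler--Ricci flow from $\omega$ is immortal.
\item[(ii)] $M$ contains no rational curve.
\item[(iii)] The universal cover of $M$ has no compact K\"ahler factor of positive dimension.
\end{enumerate}
They hold whenever $M$ is noncompact and the bisectional curvature is positive.
\end{maintheorem}

The new implication is (ii)$\Rightarrow$(i). Beyond the results above, immortality was known for maximal volume growth by Ni \cite{Ni05}, and for $U(n)$-invariant metrics on $\C^n$ by Chau, Li and Tam \cite{CLT17}. Chen and Zhu \cite{CZ05} and Ni and Tam \cite{NT03} proved that the average of $S$ over $B(x,r)$ is at most $C(x)/r$. Their constant depends on $x$, so this does not exclude a singularity at spatial infinity. Such singularities do occur for Riemannian metrics with positive curvature operator \cite{CW15}.

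OpenAI has announced a proof of Yau's conjecture that a complete noncompact K\"ahler manifold of positive bisectional curvature is biholomorphic to $\C^n$ \cite{OAIb}. We do not use it. The complex structure alone does not determine $T$, since $\C^n$ also carries complete metrics of bounded curvature with $T<\infty$ (\S\ref{sec:app}).

Our proof shows that the uniformity assumed by Ni and Tam is automatic.

\begin{corollary}\label{cor:decay}
Under the equivalent conditions of Theorem~\ref{thm:A},
\[
 \lim_{r\to\infty}\ \sup_{x\in M}\ \frac1{\vol B(x,r)}\int_{B(x,r)}S\,d\vol=0 .
\]
\end{corollary}

\subsection{The singular time}

We now drop the sign condition on the curvature. A \emph{closing sequence} in $M$ is a sequence of holomorphic maps $f_j\colon\overline\D\to M$ whose boundary lengths tend to zero and for which the limits
\[
 a=\lim_j\frac1{2\pi}\int_\D f_j^*\omega\in(0,\infty),\qquad
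 \kappa=\lim_j\frac1{2\pi}\int_\D f_j^*\Ric
\]
exist. A rational curve $C$ gives such a sequence, with $\kappa=-K_M\cdot C$. In general the discs may leave every compact set, and their boundaries may wind around collapsing directions.

\begin{maintheorem}\label{thm:B}
For every complete K\"ahler metric of bounded curvature,
\[
 T=\inf\{a/\kappa:\ (a,\kappa)\text{ comes from a closing sequence and }\kappa>0\},
\]
where $\inf\varnothing=\infty$. If $T<\infty$, the infimum is attained by a closing sequence with $\kappa\le n+1$.
\end{maintheorem}

For compact $M$, Tian and Zhang identified $T$ with the time at which $[\omega_t]$ leaves the K\"ahler cone \cite{TZ06}. The cone theorem then expresses $T$ through rational curves. Its K\"ahler form rests on Ou's uniruledness criterion \cite{Ou}, and the bound $n+1$ in that setting is due to Li, Sun, Wang and Zhou \cite{LSWZ}. For noncompact $M$, Lott and Zhang characterized $T$ by the existence of a potential with bounded derivatives that makes $\omega-t\Ric$ uniformly positive \cite{LZ11}. Theorem~\ref{thm:B} identifies the obstruction to finding such a potential. For $n=1$, compare Giesen and Topping \cite{GT11}.

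\subsection{Applications}

\begin{corollary}\label{cor:pi2}
Suppose that $(M,\omega)$ has bounded curvature and positive injectivity radius. If $[\omega]$ or $c_1(M)$ vanishes on $\pi_2(M)$, then the flow is immortal. This applies to every such metric on a contractible manifold.
\end{corollary}

\begin{corollary}\label{cor:psc}
Suppose that $(M,\omega)$ has bounded curvature and positive injectivity radius, and that $S\ge\sigma>0$. Then every point of $M$ lies on a rational curve of area at most $2\pi n(n+1)/\sigma$. In particular $M$ is not Stein.
\end{corollary}

The area bound is an equality for the Fubini--Study metric. For compact $M$, Corollary~\ref{cor:psc} follows from \cite{LSWZ}. Both corollaries fail without the assumption on the injectivity radius (\S\ref{sec:app}).

\subsection{Proof strategy}

We use the extremal disc method of OpenAI \cite{OAIa}, Li, Sun, Wang and Zhou \cite{LSWZ}, and Qin and Tian \cite{QT}. One optimizes a penalized functional over holomorphic discs, obtains boundary regularity by shrinking the optimal disc, and varies it along a holomorphic frame that is unitary on the boundary.

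\subsubsection*{Theorem~\ref{thm:B}}
Let $P(f)$ and $N(f)$ be the characteristic integrals of $\Ric$ and $\omega$ over a disc $f$. If $P-sN$ is bounded above on all discs, its envelope is a bounded barrier for the flow, and $T\ge1/s$. Otherwise, extremal discs show that for each $s'<s$ the functional $P-s'N$ is already unbounded on discs of bounded area. Suitable subdiscs then form a closing sequence. The penalties in \S\ref{sec:estimates} and the constant $n+1$ come from the compact case \cite{LSWZ}. What we add there is uniformity in the center, using only a curvature bound.

\subsubsection*{Theorem~\ref{thm:A}}
This needs a new argument, because a closing sequence in a collapsed manifold need not produce a sphere. We consider discs with large derivative and almost least area. Such a disc consists of a core and a thin neck. The heat flow of the Ricci form shows that the neck has width at least $c/(1+d)$, where $d$ is the distance from the core to a base point. Hence the core cannot escape while the boundary stays in a bounded region, and an extremal disc exists. On the other hand, the boundary-unitary frame gives a variation that increases the derivative and barely moves the boundary. This contradicts extremality.

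\section{Preliminaries}

\subsection{Notation and conventions}\label{sec:notation}

For a real $(1,1)$-form $\alpha=\sqrt{-1}\sum\alpha_{i\bar j}dz^i\wedge d\bar z^j$, put $\alpha(v,w)=\sum\alpha_{i\bar j}v^i\bar w^j$ and $\alpha[v]=\alpha(v,v)$. Lengths and distances are measured with $|v|^2=\omega[v]$. We take $\Ric=-\ddb\log\det(\omega_{i\bar j})$ and $\Delta=\tr_\omega\ddb$. Constants $C,c>0$ do not depend on a disc or its center unless this is stated.

We use the following known results.
\begin{enumerate}
\item[(F1)] For $t_1<T$ and $k\ge0$, one has $|\nabla^k\mathrm{Rm}(\omega_t)|\le Ct^{-k/2}$ on $M\times(0,t_1]$. The flow preserves lower bounds for $S$ and nonnegativity of the bisectional curvature \cite{Shi89,Shi97}.
\item[(F2)] There is a smooth proper function $\varrho\ge0$ on $M$ with bounded Hessian \cite{Tam10}.
\item[(F3)] Suppose all covariant derivatives of the curvature are bounded. Then each point is the image of $0$ under a locally biholomorphic map from a ball of fixed radius in $\C^n$. The pulled-back metric is within a factor $2$ of the Euclidean one, has uniformly bounded derivatives, and is Euclidean to first order at $0$ \cite{WY20}.
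\item[(F4)] If $T<\infty$, the metrics $\omega_t$, $t<T$, are not uniformly equivalent to $\omega$. Otherwise the interior estimates of \cite{SW12}, applied in the charts (F3) for $\omega_{T/2}$, would bound the curvature up to time $T$.
\end{enumerate}

\subsection{Holomorphic discs}

A \emph{disc} is a holomorphic map $f\colon\D\to M$ of finite area, and $f(0)$ is its \emph{center}. It is \emph{closed} if it is holomorphic near $\overline\D$. Let $\mu$ be Lebesgue measure divided by $\pi$, and let $\av_r$ denote the mean over $\{|z|=r\}$. Write $f_r(z)=f(rz)$ and $\ell=\log r^{-2}$. With $\rho=|f'|^2$, define
\begin{gather*}
 A_\alpha(f)=\int_\D\alpha[f']\,d\mu=\frac1{2\pi}\int_\D f^*\alpha,\qquad
 N_\alpha(f)=\int_\D\log|z|^{-2}\,\alpha[f']\,d\mu,\\
 W(f)=\int_\D(1-|z|^2)\rho\,d\mu,\qquad
 Q(f)=\iint_{\D^2}\log\Bigl|\frac{1-z\bar w}{z-w}\Bigr|^2\rho(z)\rho(w)\,d\mu(z)\,d\mu(w).
\end{gather*}
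Put $A=A_\omega$, $N=N_\omega$, $P=N_{\Ric}$ and
\[
 \Phi_s=P-sN\qquad(s\ge0).
\]
Then $W\le N$ and $|P|\le CN$. As $r\uparrow1$, each of $A,N,W,Q$ evaluated at $f_r$ increases to its value at $f$. Let $L(f)$ be the length of the boundary of a closed disc. Writing $r'=e^{-\ell'/2}$, we have
\begin{gather}
 N_\alpha(f)-N_\alpha(f_r)=\int_0^\ell A_\alpha(f_{r'})\,d\ell',\qquad
 Q(f)\ge\int_0^\infty A(f_{r'})^2\,d\ell',\label{eq:radial}\\
 -\frac{d}{d\ell}A(f_r)=\av_r|zf'|^2\ge\frac{L(f_r)^2}{4\pi^2}.\label{eq:length}
\end{gather}
For the inequality in \eqref{eq:radial}, take $f$ closed and solve $u_{z\bar z}=-\rho$ with $u|_\T=0$. Then $Q=\int|u_z|^2d\mu$ and $\frac d{d\ell}\av_ru=A(f_r)$, and we discard the nonradial part of the energy.

The disc envelope theorem of Poletsky and Rosay \cite{Ros03}, in the form of \cite{Mag11} and \cite[Theorem~1.2]{LSWZ}, holds on every connected complex manifold. It says that
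\begin{equation}\label{eq:envelope}
 u_s(x):=-\sup\{\Phi_s(f):f\text{ closed},\ f(0)=x\}\le0
\end{equation}
is either identically $-\infty$, or is upper semicontinuous and locally integrable with
\[
 s\omega-\Ric+\ddb u_s\ge0 .
\]

The curvature bound gives $\rho_{z\bar z}\ge-C\rho^2$. By \cite[Lemma~4.3.2]{MS}, there is $\varepsilon_0>0$ such that
\begin{equation}\label{eq:eps}
 \int_{B(z,r)}\rho\,d\mu\le\varepsilon_0\quad\Longrightarrow\quad
 r^2\rho(z)\le C\int_{B(z,r)}\rho\,d\mu
\end{equation}
whenever $B(z,r)\subset\D$. No lower bound on the injectivity radius enters here. In particular $N(f)\le C$ if $A(f)\le\varepsilon_0$.

We call a disc \emph{regular} if $A(f)-A(f_r)=O(1-r)$ as $r\uparrow1$.

\begin{lemma}\label{lem:compact}
\textup{(i)} A sequence of discs with a common center and with $A+Q$ bounded has a locally uniformly convergent subsequence. Along it, $A$ and $Q$ are lower semicontinuous, and $N$, $P$ and $W$ converge to their values at the limit.

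\textup{(ii)} A regular disc satisfies, with a constant depending on $f$,
\begin{equation}\label{eq:class}
 |df|^2\le C_f/(1-|z|),\qquad \av_r|df|^2\le C_f .
\end{equation}
\end{lemma}

\begin{proof}
(i) The kernel of $Q$ is nonnegative and has a logarithmic pole on the diagonal. Hence a ball of radius $r$ in a fixed compact subset of $\D$ carries area $O(|\log r|^{-1/2})$. By \eqref{eq:eps} the derivatives are locally bounded, and completeness gives a convergent subsequence. Semicontinuity is Fatou's lemma. The weights defining $N$, $P$ and $W$ are integrable and vanish on $\T$, so the area bound gives their convergence.

(ii) For $|z|=r$ near $1$, apply \eqref{eq:eps} on $B(z,(1-r)/2)$. These balls lie in an annulus of area $O(1-r)$, which gives the first bound. Each point of the annulus belongs to the balls with centers in an arc of length $O(1-r)$. Averaging over $z$ gives the second bound.
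\end{proof}

A map satisfying \eqref{eq:class} is H\"older continuous, so it extends to $\overline\D$ by completeness. Its differential is in $L^3(\D)$ and its boundary values are in $W^{1,2}(\T)$. The bounds \eqref{eq:class} are preserved by products and by composition with smooth maps. They hold for every holomorphic function with boundary values in $W^{1,2}(\T)$.

\subsection{Boundary-unitary frames}

The next two lemmas are local near the compact image of the disc. They are versions of computations in \cite{OAIa,LSWZ,QT}, and the factorization goes back to Wiener and Masani \cite{WM57}. We include the proofs.

\begin{lemma}\label{lem:frame}
Let $f$ be a regular disc. Then $f^*T_M$ has a holomorphic frame $B=(B_1,\dots,B_n)$ that is continuous on $\overline\D$ and unitary on $\T$. For every $\C^n$-valued function $p$ holomorphic near $\overline\D$, there is a holomorphic family of discs $f^\tau$ with $f^0=f$ and
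\[
 \partial_\tau f^\tau|_{\tau=0}=V:=Bp .
\]
If $p(0)=0$, the center is fixed. For each bounded smooth form $\alpha$, the density $\alpha[(f^\tau)']$ depends smoothly on $\tau$ in $L^{3/2}(\D)$.
\end{lemma}

\begin{proof}
By Forstneri\v c's theorem \cite[Theorem~1.2]{For07}, the graph of $f$ over $\overline\D$ has a neighbourhood that is biholomorphic, preserving the first coordinate, to an open subset of $\C\times\C^n$. Thus $f(z)=\Theta(z,y(z))$, where $\Theta(z,\cdot)$ is locally biholomorphic and $y$ satisfies \eqref{eq:class}. The Gram matrix $\Gamma$ of the frame $\partial_y\Theta$ is positive definite and lies in $W^{1,2}(\T)$.

Let $\Pi_k$ project onto the Fourier modes $0,\dots,k$. By positivity, $\Pi_k(\Gamma U_k)=I$ has a matrix polynomial solution $U_k$ of degree at most $k$, bounded in $L^2$. Differentiate in the angle and pair with $U_k'$. This gives
\[
 c\|U_k'\|_2\le\|\Gamma'\|_2\|U_k\|_\infty\le C(1+\|U_k'\|_2)^{1/2}.
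\]
So a subsequence converges weakly in $W^{1,2}(\T)$ to a holomorphic matrix $U$, and $\Gamma U-I$ has only negative modes. The Hermitian matrix $U^*\Gamma U$ has no positive modes, so it is a constant $H$. It is positive definite because $\Gamma U$ has mean $I$.

Suppose $U(\zeta)v=0$ with $|\zeta|<1$. Then $zUv/(z-\zeta)$ has only positive modes, so it is orthogonal to $\Gamma Uv$. Their inner product is $v^*Hv$, and therefore $v=0$. Thus $U$ is invertible on $\overline\D$. Replace $U$ by $UH^{-1/2}$, and put $B=(\partial_y\Theta)U$ and $f^\tau=\Theta(z,y+\tau Up)$. The last assertion holds because $y'$ and $U'$ are in $L^3$.
\end{proof}

For a functional $F$, write $\partial F(V)$ and $\Lv F(V)$ for $\partial_\tau F(f^\tau)$ and $\partial_\tau\partial_{\bar\tau}F(f^\tau)$ at $\tau=0$.

\begin{lemma}\label{lem:var}
Let $f$, $B$ and $V$ be as in Lemma~\ref{lem:frame}, and let $\Gamma_B$ be the Gram matrix of $B$.
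\begin{enumerate}
\item[(i)] $\av_r\log\det\Gamma_B=P(f)-P(f_r)$.
\item[(ii)] $|\partial A(V)|\le e\,(\av_1|V|^2)^{1/2}$, where $e^2=\limsup_{r\uparrow1}(A(f)-A(f_r))/\ell$.
\item[(iii)] If $V(0)=0$ and $\alpha$ is closed and bounded, then
\begin{gather*}
 \partial N_\alpha(V)=\int_\D\alpha(V,f')\,\frac{d\mu}z,\qquad \Lv N_\alpha(V)=\av_1\alpha[V],\\
 \Lv W(V)=\av_1|V|^2-\int_\D|V|^2d\mu,\qquad \Lv Q(V)\le2A(f)\max_\T|V|^2 .
\end{gather*}
\item[(iv)] If $V_j=p_jB_j$, where the $p_j$ are finite Blaschke products of total degree $d$, then
\[
 \sum_j\Lv A(V_j)\le d-A_{\Ric}(f).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Jensen's formula, since $(\log\det\Gamma_B)_{z\bar z}=-\Ric[f']$ and $\Gamma_B=I$ on $\T$.

The functionals $A,N_\alpha,W$ are bounded linear forms in the densities on $L^{3/2}$, and $Q$ is a bounded quadratic form. Dilation is strongly continuous on $L^{3/2}$. We may therefore compute with the smooth families $(f^\tau)_r$ and let $r\uparrow1$. Closedness of $\alpha$ gives
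\[
 \partial_\tau\alpha[f']=\partial_z\alpha(V,f'),\qquad
 \partial_\tau\partial_{\bar\tau}\alpha[f']=\alpha[V]_{z\bar z}.
\]
The first identity gives $\partial_\tau A((f^\tau)_r)=\av_r\omega(V,zf')$, and (ii) follows from \eqref{eq:length}. Integration by parts gives the three equalities in (iii).

For $Q$, solve $u_{z\bar z}=-\rho$ and $v_{z\bar z}=-\rho_\tau$ with zero boundary values. Let $h$ be the harmonic extension of $|V|^2$ from $\T$. Then
\[
 \tfrac12\Lv Q=\int u\,(|V|^2)_{z\bar z}\,d\mu+\int\rho_\tau\bar v\,d\mu
 =\int\rho\,(h-|V|^2)\,d\mu+\int|v_{\bar z}|^2d\mu .
\]
Since $\int|v_{\bar z}|^2=\int\rho_\tau\bar v=-\int\omega(V,f')\overline{v_{\bar z}}$, the last integral is at most $\int\rho|V|^2d\mu$. Hence $\Lv Q\le2\int\rho h\,d\mu$.

For (iv), let $\Gamma_V$ be the Gram matrix of the $V_j$. The function $g=\tr\Gamma_V-\log\det\Gamma_V-n$ is nonnegative and vanishes on $\T$. For $r$ near $1$,
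\[
 \int_{|z|<r}(\tr\Gamma_V)_{z\bar z}\,d\mu=d-A_{\Ric}(f_r)+\frac r2\,\frac d{dr}\av_rg .
\]
The left side tends to $\sum_j\Lv A(V_j)$. So the last term has a limit, and this limit is not positive.
\end{proof}

\section{Estimates for holomorphic discs}\label{sec:estimates}

In this section $E\subset M$ is an arbitrary nonempty set, and all discs have their centers in $E$.

\subsection{Reduction to bounded area}

\begin{proposition}\label{prop:bounded}
Let $s\ge0$. Suppose that, for every $a>0$,
\[
 C(a):=\sup\{\Phi_s(f):A(f)\le a\}<\infty .
\]
Then $\Phi_{s'}$ is bounded above on all closed discs, for every $s'>s$.
\end{proposition}

\begin{proof}
Put $\varepsilon=(s'-s)/2$. Fix $x\in E$ and $0<\delta\le1$. On discs with center $x$ and $Q<\infty$, consider
\[
 F=\Phi_s-\varepsilon N-\varepsilon W-\delta(A+Q).
\]
For a disc $f$ and $a>0$, let $r(a)$ be the largest $r\le1$ with $A(f_r)\le a$.

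\textbf{Step 1. A regular maximizer.} By \eqref{eq:radial},
\[
 \Phi_s(f)\le C(a)+C\bigl(N(f)-N(f_{r(a)})\bigr)\le C(a)+CQ(f)/a .
\]
Taking $a=2C/\delta$ shows that $F$ is bounded above and that $A+Q$ is bounded along a maximizing sequence. Lemma~\ref{lem:compact} gives a maximizer $g$. The inequality $F(g_r)\le F(g)$ implies
\[
 \delta\bigl(A(g)-A(g_r)\bigr)\le\Phi_s(g)-\Phi_s(g_r)\le CA(g)\,\ell .
\]
Thus $g$ is regular.

\textbf{Step 2. Second variation.} Take $V_j=zB_j$. Since $\sum_j\Lv F(V_j)\le0$, Lemma~\ref{lem:var} gives
\[
 \int_\D|z|^2\tr\Gamma_B\,d\mu\le K:=C\bigl(1+\delta A(g)\bigr),
\]
where $C$ depends only on $s$, $\varepsilon$ and the curvature bound. For any $r\le1$ there is therefore $r'\in[r/2,r]$ with $\av_{r'}\tr\Gamma_B\le3Kr^{-4}$. The arithmetic--geometric mean inequality and Lemma~\ref{lem:var}(i) yield
\begin{equation}\label{eq:det}
 P(g)\le P(g_{r'})+n\log(3K)+2n\ell .
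\end{equation}

\textbf{Step 3. A uniform bound.} Apply \eqref{eq:det} with $r=r(a)$ and $a=2n/\varepsilon$. By \eqref{eq:radial}, $\varepsilon N(g)\ge\varepsilon a\ell=2n\ell$. Hence
\[
 F(g)\le\Phi_s(g_{r'})+n\log(3K)-\delta A(g)\le C(a)+\sup_{y\ge0}\bigl(n\log(3C(1+y))-y\bigr).
\]
The right side is independent of $x$ and $\delta$. It bounds $F(f)$ for every closed disc $f$. Let $\delta\downarrow0$ and use $W\le N$.
\end{proof}

\subsection{The sharp area bound}

\begin{proposition}\label{prop:sharp}
Let $0<s<s'$, and suppose that $\Phi_{s'}$ is unbounded above on closed discs. Then there are closed discs $f_j$ with
\[
 \Phi_s(f_j)\to\infty,\qquad \limsup_jA(f_j)\le(n+1)/s .
\]
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:bounded}, $\Phi_s$ is unbounded on discs of some bounded area. Hence
\[
 m(k):=\inf_f\bigl(A(f)+ke^{-\Phi_s(f)}\bigr)
\]
increases to a finite limit as $k\to\infty$. Choose a closed disc $f$ within $1/k$ of this infimum, and choose $0<\beta<1/k$ with $\beta Q(f)\le1/k$. By Lemma~\ref{lem:compact}, the functional $J=A+\beta Q+ke^{-\Phi_s}$ has a minimizer $g$ among discs with center $f(0)$. Put $\lambda=ke^{-\Phi_s(g)}$. Then
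\[
 m(k/2)+\lambda/2\le J(g)\le m(k)+2/k .
\]
So $A(g)$ stays bounded, $\lambda\to0$ and $\Phi_s(g)\to\infty$ as $k\to\infty$.

The inequality $J(g)\le J(g_r)$ shows that $g$ is regular and that $\Phi_s(g_r)\le\Phi_s(g)$. Letting $r\uparrow1$ in \eqref{eq:radial} gives
\begin{equation}\label{eq:slope}
 A_{\Ric}(g)\ge sA(g).
\end{equation}

After a constant unitary change of frame, $\partial\Phi_s(zB_j)=0$ for $j\ge2$. Put $V_j=zB_j$ for these $j$, and also for $j=1$ if $\partial\Phi_s(zB_1)=0$. Otherwise we use Hersch's balancing argument \cite{Her70}. Let $p_\zeta=(z-\zeta)/(1-\bar\zeta z)$. By Lemma~\ref{lem:var}(iii) and dominated convergence, the function $\zeta\mapsto\partial\Phi_s(zp_\zeta B_1)$ extends continuously to $\overline\D$, with boundary values $-\zeta\,\partial\Phi_s(zB_1)$. It therefore has a zero $\zeta\in\D$, and we put $V_1=zp_\zeta B_1$.

Now $\partial\Phi_s(V_j)=0$ for all $j$, and the total degree is at most $n+1$. Lemma~\ref{lem:var} gives
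\[
 0\le\sum_j\Lv J(V_j)\le n+1-A_{\Ric}(g)+2n\beta A(g)+C\lambda .
\]
With \eqref{eq:slope}, this gives $sA(g)\le n+1+o(1)$. Replace $g$ by $g_r$ with $r$ close to $1$.
\end{proof}

\begin{lemma}\label{lem:closing}
Let $f_j$ be closed discs of bounded area with $\Phi_s(f_j)\to\infty$. For large $j$ there are subdiscs $g_j=(f_j)_{r_j}$ with
\[
 A(g_j)\ge\varepsilon_0,\qquad A_{\Ric}(g_j)\ge sA(g_j),\qquad L(g_j)\to0 .
\]
\end{lemma}

\begin{proof}
Subdiscs of area at most $\varepsilon_0$ have $\Phi_s\le C$, and the integrand $A_{\Ric}-sA$ in \eqref{eq:radial} is bounded. So the set of $\ell$ for which $(f_j)_r$ satisfies the first two inequalities has measure tending to infinity. By \eqref{eq:length}, $\int_0^\infty L((f_j)_r)^2\,d\ell$ is bounded.
\end{proof}

\section{The singular time}

\subsection{From disc bounds to existence of the flow}

Put $\varphi(t)=\int_0^t\log(\omega_{t'}^n/\omega^n)\,dt'$. Then
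\begin{equation}\label{eq:potential}
 \omega_t=\omega-t\Ric+\ddb\varphi,\qquad \ddot\varphi=-S(\omega_t).
\end{equation}
By (F1), $\varphi$ and $\dot\varphi$ are bounded above on $M\times[0,T)$ if $T<\infty$. Also $|\nabla\varphi(t)|$ is bounded for each $t<T$, because $t^{-1/2}$ is integrable at $0$.

\begin{lemma}\label{lem:flow}
Let $s>0$. If $\Phi_s$ is bounded above on all closed discs in $M$, then $T\ge1/s$.
\end{lemma}

\begin{proof}
We follow the maximum principle argument of \cite{TZ06}, with a nonsmooth barrier. Suppose that $c:=1-sT>0$. The envelope $u=u_s$ of \eqref{eq:envelope} is bounded, and for $0\le t<T$,
\begin{equation}\label{eq:barrier}
 \omega-t\Ric+\ddb(tu)\ge c\,\omega .
\end{equation}
Put $h=\tr_{\omega_t}\omega$, and let $\Delta_t$ be the Laplacian of $\omega_t$. The parabolic Schwarz inequality \cite{ST07} gives $(\partial_t-\Delta_t)\log h\le C_0h$, where $C_0\ge0$ bounds the bisectional curvature of $\omega$. Set $b=(C_0+2)/c$. Take $\gamma>0$ so small that $\gamma\ddb\varrho\le\omega$, with $\varrho$ as in (F2), and consider
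\[
 H=\log h-b\varphi+btu-Kt-\gamma\varrho .
\]
This function is upper semicontinuous, so it attains its maximum on $M\times[0,t_1]$ for each $t_1<T$.

Suppose that the maximum is attained at a time $t>0$. Up to a constant, the smooth function $-\log h+b\varphi+\gamma\varrho$ touches $btu$ from above at that point. It therefore satisfies there the lower Hessian bound that \eqref{eq:barrier} gives for $btu$. Taking the trace and using \eqref{eq:potential}, we obtain
\[
 -\Delta_t\log h+bn+h\ge bc\,h .
\]
The time derivative at the same point gives $\partial_t\log h-b\dot\varphi-K\ge0$, since $u\le0$. Add these inequalities and use $-\dot\varphi\le n\log h$. The result is
\[
 h\le bn\log h+bn-K ,
\]
which is impossible for a large constant $K$ depending only on $bn$.

Thus $H\le\log n$. Letting $\gamma\downarrow0$ bounds $h$ on $M\times[0,T)$. Together with the upper bound for $\dot\varphi$, this makes the $\omega_t$ uniformly equivalent to $\omega$, contrary to (F4).
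\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

Let $f_j$ be a closing sequence and let $t<T$. By \eqref{eq:potential} and Stokes' theorem, $A_{\omega_t}(f_j)\to a-t\kappa$. Since $\omega_t$ is uniformly equivalent to $\omega$, this limit is positive. Hence $T\le a/\kappa$ if $\kappa>0$.

Suppose $T<\infty$, and let $0<s<s'<1/T$. By Lemma~\ref{lem:flow}, $\Phi_{s'}$ is unbounded above. Apply Proposition~\ref{prop:sharp} with $E=M$, and then Lemma~\ref{lem:closing}. Letting $s\uparrow1/T$ along a diagonal sequence gives a closing sequence with
\[
 \varepsilon_0\le a\le(n+1)T,\qquad \kappa\ge a/T .
\]
By the first paragraph, $\kappa=a/T\le n+1$. \qed

\section{Nonnegative bisectional curvature}\label{sec:nonneg}

In \S\S\ref{sec:heat}--\ref{sec:min} we assume that the bisectional curvature is nonnegative, that all covariant derivatives of the curvature are bounded, and that at \emph{one} point $x_0$,
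\begin{equation}\label{eq:onepoint}
 \lim_{r\to\infty}\frac1{\vol B(x_0,r)}\int_{B(x_0,r)}S\,d\vol=0 .
\end{equation}

\subsection{The heat flow of the Ricci form}\label{sec:heat}

The following deformation comes from the work of Mok, Siu and Yau \cite{MSY81} and Ni and Tam \cite{NT03}. Put
\[
 S_t=e^{t\Delta}S,\qquad \alpha_t=\Ric+\ddb\int_0^tS_{t'}\,dt' .
\]

\begin{lemma}\label{lem:heat}
We have $\alpha_t\le S_t\,\omega$ and $\sup_{B(x_0,\sqrt t)}S_t\to0$ as $t\to\infty$. There is a constant $C_1$ such that every closed disc satisfies
\[
 A_{\Ric}(f)\le A_{\alpha_t}(f)+C_1\sqrt t\,L(f).
\]
\end{lemma}

\begin{proof}
The form $\alpha_t$ is closed, has trace $S_t$, and is bounded on bounded time intervals. By the K\"ahler identities it solves the Hodge heat equation. The Bochner formula for $(1,1)$-forms and the sign of the bisectional curvature give $(\partial_t-\Delta)|\alpha_t|\le0$. Hence $|\alpha_t|\le e^{t\Delta}|\Ric|\le S_t$.

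For $x\in B(x_0,\sqrt t)$, the Li--Yau heat kernel bound \cite{LY86} and volume doubling bound $S_t(x)$ by a sum over $i\ge0$ of the averages of $S$ on $B(x_0,2^i\sqrt t)$. The coefficients are summable and independent of $t$. So \eqref{eq:onepoint} gives the second assertion.

Since $\Ric\ge0$, we have $|\nabla S_t|\le Ct^{-1/2}\sup S$ \cite{LY86}. Integration in $t$ and Stokes' theorem give the last assertion.
\end{proof}

\subsection{Discs of bounded area and large derivative}

For a disc $f$, put
\[
 R=|f'(0)|,\qquad b(f)=\sup_{z\in\D}(1-|z|^2)|f'(z)| .
\]
We call $f$ \emph{normalized} if $R>0$ and $b(f)\le2R$. In that case $G(w)=f(w/R)$ satisfies $|G'(0)|=1$, and $|G'|\le3$ on $\{|w|\le R/2\}$. For a holomorphic section $V$ of $f^*T_M$ near $0$, put
\[
 \Lambda(V)=R^{-2}\,\omega\bigl(\nabla_zV(0),f'(0)\bigr).
\]
Along a family with variation field $V$ and real parameter $\tau$, the derivative of $\log|f'(0)|$ is $\operatorname{Re}\Lambda(V)$. The center may move.

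\begin{lemma}\label{lem:growth}
For every $a>0$ there are $w_*\ge1$, $\beta\in(0,1)$ and $c>0$ with the following property. Let $f$ be a normalized disc with $A(f)\le a$ and $R\ge2w_*$. Then:
\begin{enumerate}
\item[(i)] $A_{\Ric}(f_{w_*/R})\ge1/2$.
\item[(ii)] If $f$ is regular, there is a field $V=B(v_0+zv_1)$, with $v_0,v_1\in\C^n$, such that
\[
 \av_1|V|^2=1,\qquad \Lambda(V)\ge cR^\beta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose $A_{\Ric}(f_{w/R})<1/2$ for some $w\in[1,R]$. Since $\Ric\ge0$ and $|G'|\le3$ on the unit disc, \eqref{eq:radial} gives $P(f_{w'/R})\le C+\log w'$ for $1\le w'\le w$. The holomorphic sectional curvature in a unit direction is at most the Ricci curvature in that direction. Hence $(\log|G'|^2)_{w\bar w}\ge-\Ric[G']$. By Jensen's formula, the mean of $|G'|^2$ on the circle of radius $w'$ is at least $c/w'$. Thus $a\ge2c(w-1)$, which bounds $w$.

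(ii) There are row vectors $\lambda_0,\lambda_1$ with $\Lambda(Bp)=\lambda_0p(0)+\lambda_1p'(0)$. Define
\[
 \xi=(\lambda_0+\lambda_1/z)B^{-1}.
\]
This is a meromorphic section of $f^*T_M^*$ with at most a simple pole, at $0$. For every holomorphic $V$, the constant Laurent coefficient of $\xi(V)$ is $\Lambda(V)$. Put $M(w)=\av_{w/R}|\xi|^2$. Since $B$ is unitary on $\T$,
\[
 M(R)=|\lambda_0|^2+|\lambda_1|^2 ,
\]
and $M(R)^{1/2}$ is the largest value of $\Lambda$ on the unit fields in (ii). We must bound $M(R)$ from below.

The bisectional curvature is nonnegative, so $\log|\xi|$ is subharmonic on $\D\setminus\{0\}$. Hence $\log M$ is a convex function of $\log w$. We show that $M$ doubles somewhere in a fixed range of radii.

On a disc $\{|w|\le w_0\}$ of fixed radius $w_0<1$, the map $G$ lifts to the chart (F3) at $G(0)$. The Christoffel symbols vanish at the origin, so in this chart $\Lambda(V)=\omega(\partial_wV(0),G'(0))$. It follows that
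\[
 \xi=\omega(\,\cdot\,,G'(0))/w+\xi_1,\qquad \xi_1\text{ holomorphic},\quad\xi_1(0)=0 .
\]
Parseval's identity and the factor $2$ in (F3) give
\[
 M(w_0/4)\le32/w_0^2+M(w_0)/4 .
\]
Put $K=128/w_0^2$. If $M(w_0)\ge K$, then $M(w_0)\ge2M(w_0/4)$.

Suppose instead that $M(w_0)<K$. Since $\Lambda(zf')=1$, the Cauchy--Schwarz inequality gives $M(w)\,\av_{w/R}|zf'|^2\ge1$. By \eqref{eq:length}, the second factor has integral at most $a$ with respect to $\log w^2$. So there is $w\in[1,e^{Ka}]$ with $M(w)\ge2K\ge2M(w_0)$.

Enlarge $w_*$ so that $w_*\ge e^{Ka}$. In both cases there are radii $w_0/4\le w'<w''\le w_*$ with $M(w'')\ge\max\{K,2M(w')\}$. Convexity now gives
\[
 M(R)\ge K(R/w_*)^{2\beta},\qquad 2\beta=\frac{\log2}{\log(4w_*/w_0)} .\qedhere
\]
\end{proof}

\subsection{Area controls the derivative}\label{sec:min}

\begin{proposition}\label{prop:main}
For every $a>0$, the derivative $|f'(0)|$ is bounded on the set of all discs in $M$ with $A(f)\le a$.
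\end{proposition}

\begin{proof}
Put $a(R)=\inf\{A(f):|f'(0)|\ge R\}$, with no condition on the center. This function increases to a limit $a_*$, and $a_*\ge\varepsilon_0$ by \eqref{eq:eps}. Suppose that $a_*<\infty$. Fix $\eta>0$ with
\begin{equation}\label{eq:eta}
 3\eta<a_*,\qquad 2\eta\sup S\le\tfrac18,\qquad 8\pi C_1\eta\le\tfrac12 .
\end{equation}
Take $w_*,\beta,c$ from Lemma~\ref{lem:growth} with $a=2a_*$. Choose $w_1\ge w_*$ with $a(w_1)\ge a_*-\eta$. Let $\mathcal F$ be the set of discs with
\[
 A(f)\le a_*+\eta,\qquad R=|f'(0)|\ge4w_1 .
\]

We measure the position of the boundary as follows. The function $d(x_0,f)$ lies in $W^{1,2}(\D)$. Let $h_f\ge0$ be the harmonic function with the same trace, and put $\Psi(f)=h_f(0)$. For an automorphism $\phi$ of $\D$ we have $h_{f\circ\phi}=h_f\circ\phi$. By Dirichlet's principle, $|\nabla h_f|\le CA(f)^{1/2}$ on $\{|z|\le1/2\}$. Integration along radii gives
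\begin{equation}\label{eq:psi}
 |\Psi(f)-\Psi(f_r)|\le\tfrac12\,\ell^{1/2}\bigl(A(f)-A(f_r)\bigr)^{1/2}.
\end{equation}
In particular, $\Psi$ is continuous under locally uniform convergence with bounded area.

\textbf{Step 1. There is only one core.} Let $f\in\mathcal F$, and suppose that $(1-|z|^2)|f'(z)|\ge R$. By the definition of $a(w_1)$, the pseudohyperbolic discs of radius $w_1/R$ about $0$ and about $z$ each carry area at least $a_*-\eta$. By \eqref{eq:eta} they intersect. Hence
\begin{equation}\label{eq:near}
 |z|\le2w_1/R\le\tfrac12 .
\end{equation}
So $b(f)$ is attained at a point satisfying \eqref{eq:near}. Moving that point to the origin by an automorphism gives a normalized disc $g\in\mathcal F$ with $|g'(0)|=b(f)$. Harnack's inequality gives $\Psi(g)\le3\Psi(f)$.

\textbf{Step 2. The boundary controls the core.} We claim that $b(f)$ and $d(x_0,f(0))$ are bounded on $\mathcal F$ in terms of $\Psi(f)$. By Step~1 we may assume that $f$ is normalized. Put $d=d(x_0,f(0))$ and $r_1=w_1/R$. The core $f(r_1\D)$ lies in $B(x_0,d+3w_1)$. The neck $\{r_1<|z|<1\}$ has area at most $2\eta$.

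By Lemma~\ref{lem:heat}, there is a constant $K\ge3w_1$ such that, for $\sqrt t=d+K$, we have $2a_*S_t\le1/8$ on $B(x_0,\sqrt t)$. For $r_1\le r<1$, Lemmas~\ref{lem:growth}(i) and~\ref{lem:heat} give
\[
 \tfrac12\le A_{\Ric}(f_r)\le\tfrac18+2\eta\sup S+C_1\sqrt t\,L(f_r).
\]
Hence $L(f_r)\ge1/(4C_1\sqrt t)$ throughout the neck. Integrating \eqref{eq:length}, we obtain
\begin{equation}\label{eq:modulus}
 \log(R/w_1)^2\le128\pi^2C_1^2\,\eta\,(d+K)^2 .
\end{equation}
By \eqref{eq:psi}, \eqref{eq:modulus} and \eqref{eq:eta},
\[
 \Psi(f)\ge\Psi(f_{r_1})-8\pi C_1\eta\,(d+K)\ge d-3w_1-\tfrac12(d+K).
\]
This bounds $d$, and then \eqref{eq:modulus} bounds $R$. The claim follows.

\textbf{Step 3. An extremal disc.} For a large constant $k$, consider
\[
 J(f)=A(f)+\delta\,\Psi(f)+k\,|f'(0)|^{-\beta}
\]
on all discs in $M$ with $f'(0)\ne0$. There are discs with area at most $a_*+\eta/4$ and arbitrarily large derivative. So we can choose $\delta\in(0,1]$, depending on $k$, with $\inf J<a_*+\eta$. A disc with $J\le a_*+\eta$ satisfies $R^\beta\ge k/(2a_*)$ and $\Psi\le2a_*/\delta$. For large $k$ it therefore lies in $\mathcal F$. By Step~2 a minimizing sequence is a normal family, and its limit $f$ minimizes $J$.

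For large $k$, the disc $f$ is normalized. Otherwise the recentered disc $g$ of Step~1 would satisfy, by \eqref{eq:near},
\[
 J(g)-J(f)\le Cw_1/R-k(1-2^{-\beta})R^{-\beta}<0 .
\]

The inequality $J(f)\le J(f_r)$, together with \eqref{eq:psi} and $kR^{-\beta}\le2a_*$, gives
\[
 A(f)-A(f_r)\le\tfrac12\,\ell^{1/2}\bigl(A(f)-A(f_r)\bigr)^{1/2}+2a_*(r^{-\beta}-1).
\]
Thus $f$ is regular, and the number $e$ in Lemma~\ref{lem:var}(ii) is bounded independently of $k$ and $\delta$.

\textbf{Step 4. First variation.} Take $V$ from Lemma~\ref{lem:growth}(ii) and the corresponding family $f^\tau$ from Lemma~\ref{lem:frame}. For real $\tau\downarrow0$, the area increases by at most $2e\tau+o(\tau)$. The term $\Psi$ is the boundary mean of a $1$-Lipschitz function, so it increases by at most $\tau+o(\tau)$. Minimality gives
\[
 0\le2e+\delta-k\beta R^{-\beta}\Lambda(V)\le2e+1-k\beta c .
\]
This is false for large $k$. Therefore $a_*=\infty$.
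\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

We use the structure theorem of Ni and Tam \cite[\S5]{NT03}. A simply connected complete K\"ahler manifold of nonnegative bisectional curvature is a product $N_0\times M'$ with $N_0$ compact. The factor $M'$ carries a smooth strictly plurisubharmonic function, and the average of its scalar curvature on $B(x_0,r)$ is $O(1/r)$.

If (iii) holds, the universal cover carries a strictly plurisubharmonic function, which gives (ii). A compact factor is biholomorphic to a Hermitian symmetric space of compact type by Mok's theorem \cite{Mok88}, so it contains rational curves. Thus (ii) and (iii) are equivalent. They hold for noncompact $M$ of positive bisectional curvature, since the universal cover is then noncompact and is not a product.

The pullback of $T_M$ to a rational curve $C$ is semipositive and contains $T_{\mathbb P^1}$ as a subsheaf. So $-K_M\cdot C\ge2$, and $T<\infty$ by Theorem~\ref{thm:B}. Hence (i) implies (ii).

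Assume (ii), and fix $0<t_0<T$. By (F1), the lift of $\omega_{t_0}$ to the universal cover has nonnegative bisectional curvature, with all covariant derivatives of the curvature bounded. It has no compact factor, since (ii) does not involve the metric. So it satisfies \eqref{eq:onepoint}, and Proposition~\ref{prop:main} applies to it. Discs lift to the cover, and $\omega_{t_0}$ is uniformly equivalent to $\omega$. The conclusion of that proposition therefore holds on $(M,\omega)$.

Composing with automorphisms of $\D$, we find that $b(f)$ is bounded on discs of bounded area. Hence so are $N(f)$ and $P(f)$. By Proposition~\ref{prop:bounded}, with $s=0$ and $E=M$, the functional $\Phi_{s'}$ is bounded above for every $s'>0$. Lemma~\ref{lem:flow} gives $T=\infty$. \qed

\section{Applications}\label{sec:app}

\subsection{Uniform decay of the scalar curvature}

\begin{proof}[Proof of Corollary~\ref{cor:decay}]
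We have just shown that $u_s$ is bounded for each $s>0$, and it satisfies $\Delta u_s\ge S-ns$. Since $\Ric\ge0$, there is a cutoff $\chi$ equal to $1$ on $B(x,r)$ and supported in $B(x,2r)$, with $0\le\chi\le1$ and $|\Delta\chi|\le C_nr^{-2}$ \cite{CC96}. Testing against $\chi$ and using volume doubling, we get
\[
 \frac1{\vol B(x,r)}\int_{B(x,r)}S\,d\vol\le C_n'\bigl(s+r^{-2}\sup|u_s|\bigr).
\]
Let $r\to\infty$ and then $s\downarrow0$.
\end{proof}

\subsection{Positive injectivity radius}

\begin{proof}[Proof of Corollary~\ref{cor:pi2}]
The boundaries of a closing sequence eventually lie in small normal balls, where they bound smooth discs with area tending to zero. Capping them gives maps $S^2\to M$ on which $[\omega]/2\pi$ and $c_1(M)$ take values tending to $a$ and $\kappa$. Under either hypothesis, no closing sequence has both $a>0$ and $\kappa>0$. Apply Theorem~\ref{thm:B}.
\end{proof}

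\begin{proof}[Proof of Corollary~\ref{cor:psc}]
Let $0<s'<\sigma/n$. If $u_{s'}\not\equiv-\infty$, then $u_{s'}-\gamma\varrho$ attains its maximum for each $\gamma>0$. There $\gamma\varrho$ touches $u_{s'}$ from above, up to a constant. So $\gamma\Delta\varrho\ge\sigma-ns'$ at that point, which is false for small $\gamma$. Hence $u_{s'}\equiv-\infty$.

Fix $x\in M$, apply Proposition~\ref{prop:sharp} with $E=\{x\}$, and let $s\uparrow\sigma/n$. We obtain discs with center $x$ such that
\[
 N(f_j)\to\infty,\qquad \limsup_jA(f_j)\le n(n+1)/\sigma .
\]
By \eqref{eq:length}, there are $r_j\in[1/4,1/2]$ with $L((f_j)_{r_j})$ bounded. The monotonicity of area in bounded geometry then keeps the images $f_j(r_j\D)$ in a fixed compact set \cite{Sik94}. Since $N(f_j)\to\infty$, no subsequence converges smoothly near $0$. Gromov compactness \cite{IS00} gives a tree of rational curves at $0$ that passes through $x$ and has area at most $2\pi\liminf A(f_j)$.
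\end{proof}

Finally, let $n\ge3$ and consider $\omega=\ddb F(\log|z|^2)$ on $\C^n$, where $\tau=F'\in(0,1)$ solves $F''=\tau(1-\tau)^2$. This metric is complete with bounded curvature, and it has a cusp along the hyperplane at infinity. Its scalar curvature is
\[
 S=\tau^{1-n}\bigl(n(n-1)\tau^{n-2}-(\tau^n(1-\tau)^2)''\bigr)=(n+1)\bigl(2n-(n+2)\tau\bigr)\ge(n+1)(n-2).
\]
The first paragraph of the last proof and Proposition~\ref{prop:sharp} apply to it. With Lemma~\ref{lem:closing} they give a closing sequence with $\kappa>0$, so $T<\infty$. Yet $\C^n$ is contractible and has no rational curves. Thus Corollaries~\ref{cor:pi2} and~\ref{cor:psc} need the hypothesis on the injectivity radius, and closing sequences cannot be replaced by rational curves in Theorem~\ref{thm:B}.

\end{document}
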